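\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hcentering,top=1.4in,total={5.9in,8.3in}]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\can}{\mathrm{can}}
\DeclareMathOperator{\Rec}{Rec}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\PSL}{PSL}

\begin{document}

\title[Non-regular Lagrangians]{Lefschetz fibrations, commutators, and non-regular Lagrangians}
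\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a Lagrangian disk with Legendrian boundary in a simply connected $4$-dimensional Weinstein domain whose exterior cannot be built from handles of index at most $2$. This disk is not a cocore for any Weinstein structure, so it is a counterexample to a recent theorem of Breen-Roy-Wang. The construction gives non-regular exact Lagrangian fillings of every connected topological type, and non-regular closed exact Lagrangians of every orientable genus. We also show that, for each $n\geq 2$, some Stein domain of complex dimension $n$ with vanishing middle homology contains a closed exact Lagrangian torus. These results answer the regularity problem of Eliashberg-Ganatra-Lazarev, and its homological form, in the negative.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

The exact Lagrangians that are easiest to see in a Weinstein domain, such as cocores and smooth pieces of the skeleton, are unions of Liouville trajectories. Eliashberg-Ganatra-Lazarev \cite{EGL} asked whether, up to deformation, there are any others. We show that there are, already in dimension four and already among disks.

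\subsection{The regularity problem}
Let $L$ be an exact Lagrangian in a Weinstein domain $W$, either closed or with Legendrian boundary. It is \emph{regular} if some Weinstein homotopy, during which $L$ stays Lagrangian, makes the Liouville field tangent to $L$. A disk is regular exactly when it can be made the cocore of a critical handle \cite[Proposition 2.3]{EGL}.

\begin{question}[{\cite[\S 2]{EGL}, \cite[Problem 5.1]{El18}}]\label{q:EGL}
Let $L$ be an exact Lagrangian in a Weinstein domain $W^{2n}$.
\begin{enumerate}
\item Must $L$ be regular?
\item If $L$ is closed and oriented, must $[L]\in H_n(W;\Z)$ be nonzero?
\end{enumerate}
\end{question}

Earlier non-regular examples live in cobordisms with a negative end. They include Lagrangian caps \cite{EM,Lin}, closed Lagrangians in symplectizations \cite{Mur}, and the concordances of Dimitroglou Rizell-Golovko \cite{DRG1,DRG2}. For domains, the strongest statement we know of points the other way. Breen-Roy-Wang \cite[Theorem 1]{BRW} assert that every Lagrangian disk with Legendrian boundary in a $4$-dimensional Weinstein domain is a cocore for a deformation equivalent Weinstein structure.

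It is natural to try to extend that assertion to other surfaces, or to replace deformation equivalence by homotopy. Neither is possible, because the assertion itself is false.

\begin{mainthm}[Non-regular Lagrangian surfaces]\label{thm:main}
Let $L$ be a compact connected surface which has nonempty boundary or is orientable. There is a simply connected Weinstein domain $W^4$ and an exact Lagrangian embedding $L\subset W$, with Legendrian boundary, such that
\[
\pi_1(\partial W\setminus\partial L)\longrightarrow\pi_1(W\setminus L)
\]
is not surjective. No Weinstein structure on the smooth manifold $W$ has Liouville field tangent to $L$. If $L$ is a disk, then it is not a cocore for any Weinstein structure on $W$, and its exterior has no handle decomposition with all indices at most $2$.
\end{mainthm}

The obstruction depends only on the smooth pair $(W,L)$, so the choice of equivalence relation on Weinstein structures plays no role. The first part of the following corollary answers \cite[Question 1.1]{BRW}.

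\begin{corollary}\label{cor:main}
In dimension four there exist:
\begin{enumerate}
\item a symplectic disk with transverse boundary in a Weinstein domain whose exterior carries no Stein structure;
\item a Liouville domain which is not diffeomorphic to a Weinstein domain, but becomes Liouville homotopic to one after a single Weinstein $2$-handle is attached.
\end{enumerate}
\end{corollary}

\begin{remark}
We believe the difficulty in \cite{BRW} lies in the index computation of Lemma 6.5 there. The boundary of a symplectic disk is made a binding component, with Conley-Zehnder index $1$ in the \emph{page} framing. The relative normal Chern number is then computed to be $-1$ in the \emph{contact} framing of the Legendrian knot. If the page framing is $n$ relative to the disk, the index is $2n+2$. The automatic transversality argument needs $n\geq-1$, and stabilizing the open book does not ensure this. Our proofs use neither this diagnosis nor any result of \cite{BRW}. They do not conflict with the construction of Stein structures on nearly Lefschetz fibrations given there, and they leave the case $W=B^4$ untouched.
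\end{remark}

\subsection{Null-homologous exact tori}
Our second result answers Question \ref{q:EGL}(2), and with it Question \ref{q:EGL}(1), in all dimensions $2n\geq4$. Its proof is short and independent of the rest of the paper.

\begin{mainthm}[Exact tori without middle homology]\label{thm:torus}
For every $n\geq2$, the affine variety
\[
\big(\C^2\setminus\{z^2=w^3\}\big)\times(\C^*)^{n-2}
\]
deformation retracts onto a Stein domain $W$ which contains a closed exact Lagrangian torus. This domain has $H_n(W;\Z)=0$.
\end{mainthm}

\subsection{Strategy and earlier work}
The proof of Theorem \ref{thm:main} has two halves. The first is an exact surgery on a Liouville domain $E^4$ along a pre-Lagrangian torus $\Sigma\subset\partial E$. It cuts the boundary open along $\Sigma$ and leaves the interior intact. If $\Sigma$ flows back to a regular exact torus, the result is Weinstein. The second half is a Lefschetz fibration $E$ with such a torus and four thimbles $D$ that avoid it. The complement $E\setminus D$ has a connected three-sheeted cover with a section over $\partial E\setminus(\Sigma\cup\partial D)$. After surgery, the section is defined on the whole boundary away from $\partial D$.

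Several ideas come from elsewhere. Wendl \cite{Wen} attached handles of the form $(\text{surface})\times(\text{annulus})$ along pre-Lagrangian tori to obtain non-exact cobordisms. Our exact handle is a relative version of McDuff's Liouville domain with disconnected boundary \cite{McD}. Cieliebak-Lazarev-Massoni-Moreno \cite{CLMM} found closed exact tori in those non-Weinstein domains, and these are the closest precedent for Theorem \ref{thm:torus}. Exchanging area in the base of a fibration for commutators is familiar from the Milnor-Wood inequality \cite{Woo} and from Hamiltonian fibrations \cite{Ent,LT}. Surjectivity on $\pi_1$ is a classical ribbon obstruction \cite{Gor}, our covers are those of Fox $3$-colorings, and ribbon obstructions were applied to regularity of concordances in \cite{DRG1}.

\subsection*{Organization}
In \S\ref{sec:prelim} we set up the obstruction and a criterion for a Liouville domain to be Weinstein. Theorem \ref{thm:torus} is proved in \S\ref{sec:torus}. The surgery is developed in \S\ref{sec:surgery} and the Lefschetz fibration in \S\ref{sec:LF}; these two sections can be read in either order. They are combined in \S\ref{sec:proof}.

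\section{Liouville domains and marked tori}\label{sec:prelim}

We write $S^1=\R/2\pi\Z$ and $d^c\Phi=-d\Phi\circ i$. The canonical forms on $Q=T^*S^1$ and on $T^*T^2=T^2_{\theta,\varphi}\times\R^2_{p,r}$ are
\[
\lambda_Q=p\,d\theta,\qquad\lambda_{\can}=p\,d\theta+r\,d\varphi .
\]
The Liouville field of a form $\lambda$ is denoted by $Z$ or $Z_\lambda$.

\subsection{An obstruction to regularity}

\begin{definition}
Let $L$ be a properly embedded compact surface in a compact $4$-manifold $W$ with connected boundary. An \textbf{obstructing cover} is a connected three-sheeted cover of $W\setminus L$ which has a section over $\partial W\setminus\partial L$, and on which every meridian of $L$ acts as a transposition.
\end{definition}

\begin{lemma}\label{lem:obstruction}
If $(W,L)$ has an obstructing cover, then $\pi_1(\partial W\setminus\partial L)\to\pi_1(W\setminus L)$ is not surjective, and no Weinstein structure on $W$ has Liouville field tangent to $L$. If $L$ is a disk, its exterior has no handle decomposition with all indices at most $2$.
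\end{lemma}

\begin{proof}
The group $\pi_1(W\setminus L)$ permutes the sheets transitively, while the image of the boundary group fixes a sheet. This proves the first claim.

Suppose a Weinstein structure has $Z$ tangent to $L$. Its skeleton is a finite union of submanifolds of dimension at most $2$, so a generic loop in $W\setminus L$ misses it. The flow of $Z$ pushes such a loop into $\partial W$ without meeting $L$, contradicting the first claim.

If the exterior $X$ has a handle decomposition with indices at most $2$, then $\pi_1(\partial X)\to\pi_1(X)$ is onto. When $L$ is a disk, $\partial X$ is a Dehn filling of the exterior of $\partial L$, so $\pi_1(\partial W\setminus\partial L)\to\pi_1(\partial X)$ is onto as well. This again contradicts the first claim.
\end{proof}

\subsection{Recognizing Weinstein structures}
A \emph{Liouville manifold} $M$ will always be the completion of a compact Liouville domain. A \emph{subdomain} is a compact codimension zero submanifold $U\subset M$ with $Z$ pointing strictly outward along each face. We allow convex and concave corners, and round them transversely to $Z$ without comment. The forward flow identifies the completion $\widehat U$ with an open invariant subset of $M$.

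Let $\Rec(M)$, or $\Rec(\lambda)$, be the chain recurrent set of the Liouville flow on the skeleton \cite{Con}. For a subdomain $U$, it is the disjoint union of $\Rec(\widehat U)$ and a part determined by the flow on $M\setminus\widehat U$. In dimension four, we call a union of components of $\Rec(\lambda)$ \textbf{tame} if it consists of finitely many
\begin{itemize}
\item hyperbolic zeros of $Z$, and
\item circles near which $\lambda=\lambda_Q+\sigma_0$, where $\sigma_0$ is a Liouville form defined near a hyperbolic zero on a surface.
\end{itemize}
The following facts are standard.

\begin{lemma}\label{lem:standard}\leavevmode
\begin{enumerate}
\item If $\Rec(\lambda)$ is tame, there is a compactly supported function $G$ such that $(M,\lambda+dG)$ is the completion of a Weinstein domain.
\item Let $\lambda_t$, $t\in[0,1]$, be a homotopy of Liouville domain structures on $U$. There is a diffeomorphism $\Psi$ of the completions with $\Psi^*\lambda_1=\lambda_0+dG$, where $G$ has compact support. If $\lambda_t$ is independent of $t$ near a compact set $\Sigma\subset\partial U$, then $\Psi$ can be taken to be the identity far out in the cone over a neighborhood of $\Sigma$.
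\end{enumerate}
\end{lemma}

\begin{proof}
For (1), add a cutoff of the function $\epsilon p\sin\theta$ to $G$ near each circle. Close to the circle, the new flow is a product of gradient-like flows and has two hyperbolic zeros. For small $\epsilon$ no other recurrence appears, by upper semicontinuity of the chain recurrent set. A flow whose chain recurrent set is a finite set of hyperbolic zeros has a Morse Lyapunov function, which can be made constant on a transverse boundary \cite{Sma,Con}.

Part (2) is \cite[Proposition 11.8]{CE}. It is proved by Gray stability at infinity, followed by a compactly supported Moser isotopy. The Gray vector field vanishes wherever the contact form is independent of $t$, which gives the last claim.
\end{proof}

\subsection{Markings}
A \textbf{marking} of a Liouville manifold $(M^4,\lambda)$ is an embedding $j$ of a cone $T^2\times\{|p|<\delta r\}$ into the complement of the skeleton, with $j^*\lambda=\lambda_{\can}$. We freely decrease $\delta$. Suppose that a torus $\Sigma$ in the boundary of a domain $U$ has coordinates near it in which $\lambda=\lambda_{\can}$ and $\Sigma=\{p=0,\ r=r_0>0\}$. The flow then produces a marking of $\widehat U$, and we call $\Sigma$ a \textbf{marked torus}.

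\begin{definition}\label{def:regular}
A marking $j$ is \textbf{regular} if there are a compactly supported function $G$ and an embedding $J\colon T^*T^2\to M$ such that
\begin{enumerate}
\item $J^*(\lambda+dG)=\lambda_{\can}$;
\item $J=j$ on $T^2\times\{|p|<\delta r,\ r\geq R\}$ for some $\delta,R>0$;
\item the complement of the torus $J(T^2\times0)$ in $\Rec(\lambda+dG)$ is tame.
\end{enumerate}
\end{definition}

It suffices to construct $J$ near $T^2\times\{p=0,\ r\geq0\}$, since the flow extends it uniquely.

\begin{lemma}\label{lem:marking}\leavevmode
\begin{enumerate}
\item Regularity of a marked torus $\Sigma\subset\partial U$ is invariant under Liouville homotopies of $U$ which are constant near $\Sigma$.
\item Let $U\subset M$ be a subdomain with $\Rec(M)\setminus U$ tame. If a marking of $M$ is also a regular marking of $\widehat U$, then it is regular for $M$.
\item If $\Sigma\subset\partial U$ is regular, then $G$ can be chosen with support in $\Int U$. In that case $J=j$ near $\Sigma$.
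\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Lemma \ref{lem:standard}(2). For (2), extend $G$ by zero from $\widehat U$ to $M$. For (3), let $Z^t$ be the flow of $Z_\lambda$. Then
\[
e^{-t}(Z^t)^*(\lambda+dG)=\lambda+d(e^{-t}G\circ Z^t),
\]
and $G\circ Z^t$ is supported in $\Int U$ for large $t$. Replace $J$ by $Z^{-t}\circ J\circ e^t$, where $e^t$ acts by scaling the fibers. The new $J$ and $j$ agree far out and intertwine the same flows outside the support of $G\circ Z^t$. Hence they agree near $\Sigma$.
\end{proof}

\section{Proof of Theorem \ref{thm:torus}}\label{sec:torus}

We use two facts about knots in $(S^3,\xi_{\mathrm{st}})$. First, positive transverse torus knots are determined by their knot type and self-linking number \cite{Etn}. Second, the transverse push-off of a Legendrian knot $\Lambda$ has a closed neighborhood with contact form $d\varphi+\varrho^2d\theta$ whose boundary is foliated by closed Legendrian curves of framing $\mathrm{tb}(\Lambda)-1$ \cite{Gay,BE}. Here $(\varrho,\theta)$ are polar coordinates on the meridional disk.

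\begin{proof}[Proof of Theorem \ref{thm:torus}]
Put $g=z^2-w^3$, and let $\C^*$ act on $\C^2$ by $t\cdot(z,w)=(t^3z,t^2w)$. Identify $\R\times S^3$ with $\C^2\setminus0$ by $(s,x)\mapsto e^s\cdot x$, and set $\Phi=e^{2s}$. The sphere is strictly pseudoconvex, and the circle action is holomorphic and positively transverse to its complex tangencies. Hence $\Phi$ is strictly plurisubharmonic and $d^c\Phi=e^{2s}\alpha$, where $\alpha$ is a contact form for $\xi_{\mathrm{st}}$. The curve $\{g=0\}$ becomes $\R\times K$, where $K$ is a transverse right-handed trefoil with self-linking number $1$.

By the first fact, $K$ is the transverse push-off of a Legendrian trefoil with $\mathrm{tb}=1$. By the second, $K$ has a tubular neighborhood with boundary $T_0$ on which $\beta=e^{2h}\alpha|_{T_0}$ is closed for some function $h$. Moreover $\beta$ has period zero on the Seifert longitude, and period $2\pi\epsilon>0$ on the meridian. The graph
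\[
T=\{(h(x),x):x\in T_0\}\subset X:=\C^2\setminus\{g=0\}
\]
is a Lagrangian torus with $d^c\Phi|_T=\beta$.

On $X=\R\times(S^3\setminus K)$ consider
\[
\Phi_\epsilon=\Phi-\epsilon\log|g|=(e^{2s}-6\epsilon s)-\epsilon\log|g(x)|.
\]
This function is exhausting and has the same K\"ahler form as $\Phi$. Its critical set is compact, because $g|_{S^3}$ vanishes transversely along $K$. We have
\[
d^c\Phi_\epsilon|_T=\beta-\epsilon\,d\arg g .
\]
The form $d\arg g$ has period zero on the Seifert longitude and $2\pi$ on the meridian. Thus $T$ is exact for $d^c\Phi_\epsilon$.

Now use the function $\Phi_\epsilon+\sum_k(\log|z_k|)^2$ on $X\times(\C^*)^{n-2}$. A large sublevel set $W$ is a deformation retract of this variety and contains the exact torus $T\times(S^1)^{n-2}$. Since $X$ has the homology of a circle, $W$ has the homology of $T^{n-1}$.
\end{proof}

\section{Surgery along a marked torus}\label{sec:surgery}

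For $R,\delta>0$, set
\[
C=\{(p,r):r>\max(R,|p|/\delta)\},\qquad\Omega=T^*T^2\setminus(T^2\times C).
\]
We will embed $\Omega$, however thin the cone $C$ is, in the product of $Q$ with a surface of large genus.

\subsection{Commutators}
Call $H\colon[0,2\pi]\times Q\to\R$ \emph{admissible} if it is positively homogeneous of degree one in $p$ outside a compact set. The kernel of $d(\lambda_Q+H\,d\varphi)$ defines a Hamiltonian isotopy $a^H_\varphi$ of $Q$, and we call $a^H_{2\pi}$ the \emph{monodromy} of $H$. These monodromies form a group $\cG$. Because $H-p\,\partial_pH$ has compact support, Cartan's formula gives a compactly supported primitive of $(a^H_\varphi)^*\lambda_Q-\lambda_Q$ which depends smoothly on $H$.

Let $\Ham_c(Q)\subset\cG$ be the subgroup defined by compactly supported Hamiltonians. We use Banyaga's theorem \cite{Ban}: the kernel of the Calabi homomorphism
\[
\Ham_c(Q)\to\R,\qquad a^H_{2\pi}\mapsto\int H\,dp\,d\theta\,d\varphi,
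\]
is simple. In particular, each element of this kernel is a product of commutators.

\begin{lemma}\label{lem:commutators}
There is a smooth function $h(p)\geq\max(R,|p|/\delta)+2$, equal to $2|p|/\delta$ for large $|p|$, such that the monodromy of $-h$ is a product of commutators in $\cG$.
\end{lemma}

\begin{proof}
Choose $h_0$ satisfying the first two conditions, and let $a_0$ be the monodromy of $-h_0$. On each end of $Q$, the isotopy of $-h_0$ is the cotangent lift of a path of rotations of $S^1$. Regard these as paths in $\PSL_2(\R)$.

The universal cover of $\PSL_2(\R)$ is perfect. So each of the two paths is homotopic, with fixed endpoints, to a product of commutators of paths. The cotangent lift of a path in $\PSL_2(\R)$ has a Hamiltonian linear in $p$, which we may cut off so that it is supported on either chosen end. We obtain a product of commutators $g\in\cG$ such that $a_0g^{-1}$ is the monodromy of an admissible Hamiltonian $H_1$ which induces a contractible loop in $\PSL_2(\R)$ on each end.

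Contracting these loops gives a family of admissible Hamiltonians $H_t$ from $H_0=0$ to $H_1$, each inducing a loop on both ends. Their monodromies form a compactly supported symplectic isotopy with compactly supported primitives. Hence $a_0g^{-1}\in\Ham_c(Q)$.

Let $h=h_0+\beta$, where $\beta(p)$ has compact support, and let $a$ be the monodromy of $-h$. The flows of $h_0$ and $\beta$ commute, so the Calabi invariants of $ag^{-1}$ and $a_0g^{-1}$ differ by $-4\pi^2\int\beta\,dp$. Since $h_0-|p|/\delta\to\infty$, we can give $\int\beta\,dp$ any value without violating the lower bound on $h$. Choose it so that $ag^{-1}$ has Calabi invariant zero, and apply Banyaga's theorem.
\end{proof}

\subsection{The model}

\begin{proposition}\label{prop:model}
There are a connected Liouville manifold $(N,\lambda_N)$ and an embedding $\iota$ of a neighborhood of $\Omega$ into $N$, proper on $\Omega$, such that:
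\begin{enumerate}
\item $\iota^*\lambda_N=\lambda_{\can}$;
\item $\Rec(\lambda_N+dG)$ is tame for some compactly supported $G$;
\item on $\cH:=N\setminus\iota(\Int\Omega)$ there is a proper function $\bar p\colon\cH\to\R$ which, along $\iota(\partial\Omega)$ and outside a compact set, has the same sign as $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $h$ from Lemma \ref{lem:commutators}, and write the monodromy of $-h$ as a product of $m\geq1$ commutators. Let $S$ be a surface of genus $m$ with one boundary component. Choose the standard system of $2m$ disjoint arcs cutting $S$ into a disk, so that $\partial S$ crosses them in the pattern of a product of $m$ commutators. Choose a Liouville form $\sigma_S$ equal to $y\,dx$ near each arc, where $y$ runs along the arc. The completion $\widehat S$ then contains $2m$ disjoint strips $[0,2\pi]_x\times\R_y$. The complement of its skeleton is $(0,\infty)_s\times S^1_\varphi$, with $\sigma_S=s\,d\varphi$. Extend $s$ by zero over the skeleton.

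\emph{Step 1: A change of coordinates on a product.} Let $H_1,\dots,H_{2m}$ be admissible Hamiltonians vanishing near the endpoints of $[0,2\pi]$. On $N=\widehat S\times Q$ put
\[
\lambda_1=\lambda_Q+\sigma_S+\sum_kH_k(x,\cdot)\,dx,
\]
with the $k$th term supported over the $k$th strip. The substitution $y\mapsto y+H_k$ identifies $\lambda_1$ with the product form $\lambda_Q+\sigma_S$.

Away from the skeleton, $x$ is a function of $\varphi$ on each half of each strip. So on $\{s>0\}$ we have
\[
\lambda_1=\lambda_Q+(s+H_\partial)\,d\varphi
\]
for an admissible function $H_\partial$ on $S^1\times Q$. Its monodromy is a product of $m$ commutators in the monodromies of the $H_k$. Choose the $H_k$ so that it equals the monodromy of $-h$.

\emph{Step 2: Straightening the end.} The maps $g_\varphi=a^{H_\partial}_\varphi\circ(a^{-h}_\varphi)^{-1}$ form a smooth loop. Define $\Gamma(\varphi,q)=(\varphi,g_\varphi(q))$. This map is fiberwise symplectic and matches the kernels of the two relevant $2$-forms. Hence
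\[
\Gamma^*(\lambda_Q+H_\partial\,d\varphi)-(\lambda_Q-h\,d\varphi)
\]
is closed. It vanishes for large $|p|$, because there each of the two terms is the contraction of its differential with $p\,\partial_p$. It also vanishes on the fiber $\varphi=0$, which joins the two ends. It therefore equals $d\zeta$ for a compactly supported function $\zeta$ on $S^1\times Q$.

Let $\chi(s)$ vanish near $0$ and equal $1$ for $s\geq1$, and set
\[
\lambda_N=\lambda_1-d\big(\chi(s)\,\zeta\circ\Gamma^{-1}\big).
\]
On $\{s>1\}$ its pullback by $\mathrm{id}\times\Gamma$ is $p\,d\theta+(s-h(p))\,d\varphi$. Put $r=h(p)-s$ and replace $\varphi$ by $-\varphi$. This gives an embedding $\iota$ of $T^2\times\{r<h(p)-1\}$ satisfying (1). It maps $\Omega$ onto a closed subset of $\{s\geq2\}$. On $\cH$, a bound on the momentum coordinate of $Q$ gives a bound on $s$. Since $g_\varphi$ preserves each end of $Q$, this coordinate can serve as $\bar p$ in (3).

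\emph{Step 3: Convexity.} In the original coordinates on $\widehat S\times Q$,
\[
Z_{\lambda_1}(p)=p,\qquad Z_{\lambda_1}(s)=s+H_\partial-p\,\partial_pH_\partial=s+O(1).
\]
The difference $Z_{\lambda_N}-Z_{\lambda_1}$ vanishes for large $|p|$ and is independent of $s$ for $s\geq1$. So, for large $p_1$ and $s_1$, each form on the segment from $\lambda_1$ to $\lambda_N$ makes $\{|p|\leq p_1,\ s\leq s_1\}$ a Liouville domain with completion $N$.

Finally, $\sigma_S$ is homotopic to a Weinstein form on $S$ with nondegenerate zeros. The product of such a form with $\lambda_Q$ has tame recurrent set. Two applications of Lemma \ref{lem:standard}(2) give (2).
\end{proof}

\subsection{The surgery}

\begin{proposition}\label{prop:surgery}
Let $E^4$ be a connected Liouville domain with a regular marked torus $\Sigma\subset\partial E$. Let $D\subset E$ be a properly embedded Lagrangian, tangent to $Z$ near $\partial E$, with $\partial D\cap\Sigma=\varnothing$. Suppose that $E\setminus D$ has a connected three-sheeted cover such that
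\begin{enumerate}
\item every meridian of $D$ acts as a transposition;
\item the cover is trivial over $\Sigma$;
\item the cover has a section over $\partial E\setminus(\Sigma\cup\partial D)$.
\end{enumerate}
Then some Weinstein domain $W^4$ contains a Lagrangian with Legendrian boundary which is diffeomorphic to $D$ and has an obstructing cover.
\end{proposition}

\begin{proof}
Let $M=\widehat E$, and extend $D$, the cover, and the section conically. Write $\widehat D$ for the completed Lagrangian. Take $G$ and $J$ as in Definition \ref{def:regular}, and replace $\lambda$ by $\lambda+dG$. Then $\widehat D$ is still Lagrangian, and still conical outside a compact set.

Choose $\delta$ small and $R$ large, so that $J=j$ near $T^2\times\overline C$ and $J(T^2\times\overline C)$ misses $E\cup\widehat D$. Apply Proposition \ref{prop:model} and define
\[
M'=\big(M\setminus J(T^2\times C)\big)\cup_{\partial\Omega}\cH .
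\]
The Liouville forms agree near the gluing locus. In effect, we have replaced the open invariant subset $J(T^*T^2)\subset M$ by a copy $J(\Omega)\cup\cH$ of $N$.

To see that $M'$ is a Liouville manifold, take large domains $U_M\subset M$ and $U_N\subset N$. Outside a compact set, $\partial\Omega$ consists of the two invariant hypersurfaces $T^2\times\{r=\pm p/\delta>0\}$. By sliding along the flow, we can make $\partial U_M$ and $\partial U_N$ agree near these. Then $(U_M\setminus J(T^2\times C))\cup(U_N\cap\cH)$ is a Liouville domain with completion $M'$.

The flows on $M'\setminus N$ and on $M\setminus J(T^*T^2)$ are the same. Hence
\[
\Rec(M')=\Rec(N)\sqcup\big(\Rec(M)\setminus J(T^2\times0)\big).
\]
The second set is tame. The first becomes tame after adding the differential of a function with compact support in $N$. By Lemma \ref{lem:standard}(1), after one more such change, $M'$ is the completion of a Weinstein domain $W$. Enlarge $W$ by the flow so that $\partial W$ lies as far out as we wish. Then $\widehat D\cap W$ is a copy of $D$ with Legendrian boundary.

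By (2), the cover is trivial over the gluing locus, so we extend it trivially over $\cH$. It remains connected, since it is connected over $E\setminus D$. Only a compact part of the cone over $\Sigma$ survives in $M'$. So (3) provides a section over $M'\setminus(\Int\cH\cup\widehat D)$ outside a compact set. On each of the two ends of $\partial\Omega$, this section is a single sheet of the trivial cover. Extend those two sheets over $\{\bar p\gg0\}$ and $\{\bar p\ll0\}$ respectively. Since $\bar p$ is proper, we now have a section over $M'\setminus\widehat D$ outside a compact set, and in particular over $\partial W\setminus\widehat D$.
\end{proof}

\section{A Lefschetz fibration with a regular marked torus}\label{sec:LF}

This section supplies the input for the surgery.

\begin{proposition}\label{prop:input}
There is a triple $(E,\Sigma,D)$ satisfying the hypotheses of Proposition \ref{prop:surgery} in which $D$ is a union of four disjoint disks.
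\end{proposition}

We use Thurston's construction \cite{Thu} in the following form. Let $\pi$ be a submersion from a $4$-manifold to a surface with Liouville form $\sigma$, and let $\eta$ be a $1$-form with $d\eta>0$ on the fibers. On any compact set, $\lambda=\eta+K\pi^*\sigma$ is a Liouville form for large $K$, and
\begin{equation}\label{eq:thurston}
\pi_*Z_\lambda=Z_\sigma+O(1/K).
\end{equation}
To check this, split the tangent bundle into the vertical bundle and its $d\eta$-orthogonal complement. This splitting, and hence parallel transport, does not depend on $K$.

\subsection{A fibration on \texorpdfstring{$(\C^*)^2$}{the complex torus}}\label{subsec:local}
Consider
\[
f\colon(\C^*)^2\to\C,\qquad f(x,y)=x+x^{-1}+\tfrac12(y+y^{-1}).
\]
It has four nondegenerate critical points $(\pm1,\pm1)$, with values $\pm1,\pm3$. The map $(y,f)\colon(\C^*)^2\to\C^*\times\C$ is a double cover ramified along $\{x=\pm1\}$. Write $y=e^{v+i\theta}$, and $f=e^{u+i\varphi}$ where $f\neq0$. For a large constant $R$, unrelated to that of \S\ref{sec:surgery}, the functions $(y,f)$ are coordinates on
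\[
\cO=\{|v|<1,\ |f|>R/2,\ |x|>1\}.
\]
Let $c$ denote the circle $\{v=0\}\cap\cO$ in any fiber meeting $\cO$. Let $\Delta\subset\C$ be the disk of radius $3R$ about the origin, with Liouville form $\sigma=d^c|w|^2$.

On $\{R/10\leq|x|\leq10R,\ |v|\leq1\}$, the function $u-\log|x|$ is $O(1/R)$ in the $C^2$ norm of logarithmic coordinates. Cut it off and use it to perturb $(\log|x|-\log R)^2+v^2$. For $R$ large, which we now fix, this gives a strictly plurisubharmonic function $\mu$ on $(\C^*)^2$ with
\begin{equation}\label{eq:mu}
\mu=(u-\log R)^2+v^2\quad\text{near}\quad I:=\{v=0,\ R\leq|f|\leq2R\}\cap\cO .
\end{equation}

Next choose $\kappa\geq0$ supported in $(-1,1)$, with $\kappa(t)=t^2$ for $|t|\leq1/2$. On $f^{-1}(\Delta)$ put
\[
\Phi_0=v^2+\epsilon\,\kappa(\log|x|),\qquad\eta=d^c\Phi_0 .
\]
The second term of $\Phi_0$ has compact support there. Where $|\log|x||\leq1/2$, the function $\Phi_0$ is strictly plurisubharmonic. Elsewhere $y$ is a local coordinate on the fibers. So, for small $\epsilon>0$, the form $d\eta$ is positive on the fibers and K\"ahler near the critical points. On $\cO$, and for large $|v|$, the coordinates $(y,f)$ trivialize the fibration and $\eta=2v\,d\theta$.

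For large $v_0$, the set $E_0=\{f\in\Delta,\ |v|\leq v_0\}$ is therefore a Lefschetz fibration which is a product near its horizontal boundary. Let $F_0$ be its fiber over $*=3Ri$, a torus with four holes. Attach two Weinstein $1$-handles to $F_0$ to form the boundary connected sum $F$ of $F_0$ with a one-holed torus. In the new torus, fix curves $b$ and $d$ meeting transversely once. Put
\[
E_1=E_0\cup\big((F\setminus F_0)\times\Delta\big),
\]
and extend $f$ and $\eta$ as products. Let $\lambda=\eta+Kf^*\sigma$. On $\cO$ we have $\lambda=\lambda_{\can}$, with $p=2v$ and $r=2K|f|^2$.

\begin{lemma}\label{lem:E1}
For all large $K$, $(E_1,\lambda)$ is a Liouville domain and $c\times\partial\Delta$ is a regular marked torus.
\end{lemma}

\begin{proof}
On $f^{-1}(\Delta)\subset(\C^*)^2$ we have $\lambda=d^c\Phi$, where $\Phi=\Phi_0+K|f|^2$. Everything is a product outside a compact set, so $\Phi$ is strictly plurisubharmonic for large $K$. By \eqref{eq:thurston}, both $E_0$ and $E_1$ are Liouville domains. Every backward trajectory in $f^{-1}(\Delta)$ enters $E_0$, so we may regard $f^{-1}(\Delta)$ as a subset of $\widehat E_0\subset\widehat E_1$.

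For large $K$, the critical points of $\Phi$ lie in $\{|f|\leq4,\ |v|\leq v_0\}$. This set is in the interior of the compact Stein domain $U=\{\Phi\leq4KR^2\}$. Thus $\Rec(\widehat E_1)\setminus U$ consists of the two hyperbolic zeros coming from the $1$-handles. The torus $I\cap\{|f|=2R\}\subset\partial U$ defines the same marking as $c\times\partial\Delta$. By Lemma \ref{lem:marking}(2), it is enough to show that this torus is regular in $U$.

Choose $\epsilon'>0$ with $|\epsilon'\mu|\leq1/4$ on $U$, and set
\[
\Phi'=\widetilde{\max}\big(\Phi,\ 4KR^2-1+\epsilon'\mu\big).
\]
Here $\widetilde{\max}$ is a regularized maximum which equals the maximum when its arguments differ by at least $1/4$. The function $\Phi'$ is strictly plurisubharmonic. It equals $\Phi$ near $\partial U$, and equals the second argument near the torus $I\cap\{|f|=R\}$.

Near $I$ we have $\Phi=v^2+Ke^{2u}$. Together with \eqref{eq:mu}, this shows that near $I$ the function $\Phi'$ depends only on $(u,v)$, is strictly convex, and is even in $v$. So $p=\partial_v\Phi'$ and $r=\partial_u\Phi'$ complete $(\theta,\varphi)$ to coordinates near $I$. In them $d^c\Phi'=\lambda_{\can}$ and $I=T^2\times\{p=0,\ 0\leq r\leq8KR^2\}$, and they agree with the marking near $\partial U$.

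After a small perturbation away from $I$ and $\partial U$, the critical points of $\Phi'$ off $I$ are nondegenerate. The marked torus is then regular for $d^c\Phi'$. Linear interpolation from $\Phi$ to $\Phi'$ is a Liouville homotopy constant near $\partial U$, so Lemma \ref{lem:marking}(1) finishes the proof.
\end{proof}

\begin{lemma}\label{lem:cycles}
For a suitable system of vanishing paths ending at $*$, each of the vanishing cycles $a_1,\dots,a_4\subset F_0$ meets $c$ transversely in one point.
\end{lemma}

\begin{proof}
Run vertically upward from each critical value until close to $\partial\Delta$, then parallel to $\partial\Delta$ until $*$. Transport along the second part preserves $c$. Over the vertical part, a smooth thimble is parametrized by real $s,t$ through
\[
x+x^{-1}=\pm2+is^2,\qquad\tfrac12(y+y^{-1})=\pm1+it^2,
\]
where $s$ and $t$ have the signs of $\log|x|$ and $v$. The vanishing cycle is a circle $s^2+t^2=\mathrm{const}$. It meets $\{v=0\}$ transversely at the two points with $t=0$, and exactly one of these has $|x|>1$.
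\end{proof}

\subsection{A three-sheeted cover of the fiber}
Take three copies of $F$ cut along the disjoint curves $c$ and $d$. Reglue them by the transposition $(12)$ across $c$ and by $(23)$ across $d$. The resulting cover $\widetilde F\to F$ is connected and is trivialized over $\partial F$. Its first sheet is a section over $F\setminus c$.

\begin{lemma}\label{lem:psi}
For each $k$ there is a diffeomorphism $\psi_k$ of $F$, supported in the interior, such that $\psi_k(a_k)=b$ and $\psi_k$ lifts to a diffeomorphism of $\widetilde F$ which is the identity near the boundary.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:cycles}, neighborhoods of $a_k\cup c$ and $b\cup d$ are disjoint one-holed tori. Join them by a band to obtain a genus two subsurface $Y$ with connected boundary. Let $\overline Y$ be $Y$ capped with a disk, and choose a base point on $\partial Y$. The cover extends over the disk, with monodromy $\rho\colon\pi_1(\overline Y)\to S_3$.

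Choose an orientation-preserving diffeomorphism $\psi'$ of $\overline Y$ which is the identity near the disk, exchanges $a_k$ with $b$, and exchanges $c$ with $d$. Conjugation by $(13)$ exchanges $(12)$ and $(23)$. So $\rho\circ\psi'_*$ is the conjugate of $\rho$ by $(13)$.

The surface $\overline Y\setminus(a_k\cup b)$ contains based loops parallel to $a_k$ and to $b$, with monodromies $(12)$ and $(23)$. It therefore contains a based loop with monodromy $(13)$. Let $\psi''$ be obtained by pushing the capping disk around this loop inside $\overline Y\setminus(a_k\cup b)$. It is the identity near the disk and near $a_k\cup b$, and it also conjugates $\rho$ by $(13)$.

Hence $\psi_k=\psi'\circ\psi''$ preserves $\rho$ and sends $a_k$ to $b$. Its restriction to $Y$ has a lift which is the identity near $\partial Y$. Extend both maps by the identity.
\end{proof}

\subsection{The fibration and its thimbles}
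Let $\ell_k$ be the segment running vertically downward from the $k$th critical value to $\partial\Delta$. The fibration $E_1$ is trivial over $\Delta\setminus\bigcup\ell_k$. It is reglued across $\ell_k$ by a Dehn twist $\tau_k$ supported in a thin neighborhood of $a_k$.

Enlarge $\Delta$ to a genus four surface $B$ with one boundary component. Extend each $\ell_k$ over its own handle of $B$ to a point $q_k\in\partial B$, keeping the arcs disjoint. Let $\gamma_k$ be the belt circle of that handle, so $\gamma_k$ meets $\ell_k$ once and misses the other arcs. Choose an arc $e\subset B\setminus\Int\Delta$ from $*$ to $\partial B$ which misses all the $\ell_k$ and $\gamma_k$.

Extend $E_1$ to a Lefschetz fibration $\pi\colon E\to B$. It is trivial over the complement of the $\ell_k$ and $\gamma_k$, and is reglued
\begin{itemize}
\item by $\psi_k$ across $\gamma_k$;
\item by $\tau_k$ across the part of $\ell_k$ before $\gamma_k$;
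\item by $\psi_k\tau_k\psi_k^{-1}$ across the part of $\ell_k$ after $\gamma_k$.
\end{itemize}
These prescriptions are consistent at $\ell_k\cap\gamma_k$. The last map is a Dehn twist about $b$ supported away from $c$, and the vanishing cycle of $\ell_k$ in the fiber over $q_k$ is isotopic to $b$.

Let $P\subset B\setminus\Int\Delta$ be a thin regular neighborhood of $\partial\Delta\cup e\cup\partial B$. It is a pair of pants, and $B=\Delta\cup P\cup B_2$, where $B_2$ has genus four and connected boundary. Put $E_2=\pi^{-1}(B_2)$. For a thin annulus $A\subset F$ around $c$, there is a fiber-preserving embedding
\[
A\times P\subset E .
\]
It is given by the coordinates $(y,f)$ near $\partial\Delta$, and by the trivialization above along $e$ and $\partial B$. We set
\[
\Sigma=c\times\partial B .
\]

Extend $\sigma$ from $\Delta$ to a Weinstein form on $B$, in such a way that $B_2$ is a subdomain and $P$ is a cobordism from $\partial\Delta\sqcup\partial B_2$ to $\partial B$ with one saddle. We may assume that the arcs $\ell_k$ avoid the zeros of $\sigma$ and are tangent to $Z_\sigma$ near $\partial B$.

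Choose a Liouville form $\lambda_F$ on $F$ which agrees with $\eta$ near $\partial F$ and near $c$, is modeled on $\lambda_Q$ near $b$, and whose recurrent set consists of $b$, $c$, and finitely many saddles. Such a form exists because $F\setminus(b\cup c)$ is connected: attach $1$-handles to disk cotangent bundles of $b$ and $c$, scale down, and add a collar. Shrink $A$ so that $\lambda_F=p\,d\theta$ on it.

Using local trivializations and a partition of unity on $B$, extend $\eta$ from $E_1$ to $E$ so that:
\begin{enumerate}
\item[(i)] $d\eta>0$ on the fibers, and $\eta=\lambda_F$ near $\partial F\times B$;
\item[(ii)] $\eta=p\,d\theta$ on $A\times P$;
\item[(iii)] $\eta=\lambda_F$ in a local trivialization over each zero of $\sigma$ outside $\Delta$, and over each $q_k$.
\end{enumerate}
At $q_k$ we use the trivialization coming from one side of $\ell_k$.

Parallel transport along $\ell_k$ defines a thimble $D_k$, an embedded disk on which $d\eta$ vanishes \cite[\S 1.3]{Sei}. The four thimbles are disjoint, and each is Lagrangian for $\lambda=\eta+K\pi^*\sigma$.

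\begin{lemma}\label{lem:thimbles}
The form $\eta$ can be chosen so that $\partial D_k$ is exactly the curve $b$ in the fiber over $q_k$.
\end{lemma}

\begin{proof}
Choose a short segment $[0,1]_t\subset\ell_k\cap\Int B_2$. Over its initial point we have the vanishing cycle. Over its final point we have the curve obtained by transporting $b$ backward from $q_k$. These curves are isotopic, and $\eta$ has period zero on both by Stokes' theorem. Join them by a smooth cylinder fibered over $[0,1]$ which follows parallel transport near its ends. Trivialize the fibration over the segment so that the cylinder is $b\times[0,1]$.

Let $\beta$ be a closed $1$-form supported in $\Int F$ with $\int_b\beta=1$. Subtract $(\int_{b\times t}\eta)\,\beta$ from $\eta$. Now $\eta$ has period zero on every $b\times t$. So the restriction of $d\eta$ to the cylinder is $d(H\,dt)$, for a function $H$ vanishing near the ends. Extend $H$ with support in the interior of the fibers, and subtract $H\,dt$ from $\eta$.

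Cut off both corrections by a function on $B$ supported near the segment. Neither changes $d\eta$ on the fibers, and (i)--(iii) persist. The cylinder is now isotropic for $d\eta$, hence invariant under parallel transport.
\end{proof}

Put $D=\bigcup D_k$. By (iii), $D$ is tangent to the Liouville field near $\partial E$. Its boundary is disjoint from $\Sigma$, since $b\cap c=\varnothing$.

\subsection{Regularity of the marked torus}

\begin{lemma}\label{lem:regular}
For large $K$, $(E,\lambda)$ is a Liouville domain and $\Sigma$ is a regular marked torus.
\end{lemma}

\begin{proof}
By (i) and \eqref{eq:thurston}, $E$ is a Liouville domain with subdomains $E_1$ and $E_2$. By (ii), $\lambda=p\,d\theta+K\sigma$ on $A\times P$. Collar coordinates on $\partial B$ in which $K\sigma=r\,d\varphi$ make $\Sigma$ a marked torus.

By (iii), we have $\pi_*Z=Z_\sigma$ exactly near the fibers over the zeros of $\sigma$ outside $\Delta$. With \eqref{eq:thurston}, this shows that over $B\setminus\Int\Delta$ a Lyapunov function for $Z_\sigma$ strictly increases along $Z$, except on those fibers. Hence $\Rec(\lambda)\setminus E_1$ is a finite union of copies of $\Rec(\lambda_F)$, and it is tame.

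Apply Lemmas \ref{lem:E1} and \ref{lem:marking}(3). After adding to $\lambda$ the differential of a function supported in $\Int E_1$, the coordinates near $c\times\partial\Delta=\{p=0,\ r=r_1\}$ extend inward to a chart
\[
T^2\times\{|p|\leq\epsilon,\ -\epsilon\leq r\leq r_1\}\subset E_1
\]
on which $\lambda=\lambda_{\can}$. Here $\epsilon>0$ is small. Apart from the torus $\{p=r=0\}$ in this chart, all of $\Rec(\lambda)$ is now tame.

Let $A'=\{|p|\leq\epsilon\}\subset A$. Let $P'$ be the pair of pants obtained by adding the annulus $\{-\epsilon\leq r\leq r_1\}$ to $P$ along $\partial\Delta$, and write $\partial_0P'=\{r=-\epsilon\}$. Then $A'\times P'\subset E$, and there
\[
\lambda=p\,d\theta+\sigma',
\]
where $\sigma'$ is $K\sigma$ on $P$ and $r\,d\varphi$ on the annulus. The field $Z_{\sigma'}$ points inward along $\partial B_2$. It points outward along \emph{both} $\partial B$ and $\partial_0P'$. Therefore
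\[
V=E_2\cup(A'\times P')
\]
is a subdomain of $\widehat E$ with $\Sigma\subset\partial V$, and $\Rec(\lambda)\setminus V$ is tame. By Lemma \ref{lem:marking}(2), it remains to prove that $\Sigma$ is regular in $V$.

We do this by moving the circle of zeros of $\sigma'$ from one outgoing leg of $P'$ to the other. Choose a Liouville form $\sigma''$ on $P'$ with the following properties:
\begin{itemize}
\item it agrees with $\sigma'$ near $\partial B$ and near $\partial B_2$;
\item on an annular neighborhood of $\partial B$ it equals $r\,d\varphi$, where $r$ now runs from a negative value up to its value on $\partial B$;
\item the rest of $P'$ is a cobordism with one saddle, from the union of $\partial B_2$ and the inner boundary of that annulus to $\partial_0P'$.
\end{itemize}
There is no area constraint, because $\sigma''$ is not prescribed along $\partial_0P'$.

The forms $p\,d\theta+(1-t)\sigma'+t\sigma''$, extended by $\lambda$ over $E_2$, give a Liouville homotopy of $V$. It is constant near $\Sigma$ and near the concave corner. At $t=1$, the product of $A'$ with the new annulus is a chart as in Definition \ref{def:regular}. Apart from its zero section, the recurrent set consists of $\Rec(\widehat E_2)$ and the circle $c\times\{\text{saddle}\}$, so it is tame. Lemma \ref{lem:marking}(1) completes the proof.
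\end{proof}

\subsection{The cover of the thimble complement}

\begin{proof}[Proof of Proposition \ref{prop:input}]
By Lemmas \ref{lem:thimbles} and \ref{lem:regular}, it remains to construct the cover. Let $E^\circ=\pi^{-1}(B\setminus\bigcup\ell_k)$. This is an $F$-bundle whose only gluing maps are the $\psi_k$. By Lemma \ref{lem:psi}, the cover $\widetilde F\to F$ extends to a connected cover of $E^\circ$.

Topologically, $E$ is obtained from this bundle by attaching four $2$-handles along copies of $b$, with cocores $D_k$. Thus $E^\circ\subset E\setminus D$ is a homotopy equivalence, and the cover extends to $E\setminus D$. A meridian of $D_k$ is freely homotopic to the attaching circle $b$. This curve crosses $d$ once and misses $c$, so it acts as a transposition. This is condition (1) of Proposition \ref{prop:surgery}.

The lifts of the $\psi_k$ are the identity near the boundary. So the first sheet gives a section over $\partial F\times(B\setminus\bigcup\ell_k)$, and hence over the homotopy equivalent space $\partial F\times B$. It also gives a section over $(F\setminus c)\times(\partial B\setminus\{q_1,\dots,q_4\})$.

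Approaching $q_k$ from either side produces two sections over the subset $F\setminus(b\cup c)$ of the fiber over $q_k$. This subset is connected and the two sections agree on $\partial F$, so they coincide. We obtain a section over $\partial E\setminus(\Sigma\cup\partial D)$, which is condition (3).

Finally, restrict this section to either side of $\Sigma$ in $A\times\partial B$. Each restriction extends over $A\times\partial B$. The two extensions are distinct, since the first two sheets are exchanged across $c$. A three-sheeted cover of a connected space with two distinct sections is trivial. This is condition (2).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Propositions \ref{prop:surgery} and \ref{prop:input} give a Weinstein domain $W$ containing a union $L$ of four disjoint Lagrangian disks, conical near the boundary, together with an obstructing cover. We modify the pair $(W,L)$ in three steps, keeping such a cover at each step.

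\emph{Step 1: Adding bands.} At any two points of $\partial L$ we may attach a Weinstein $1$-handle containing a Lagrangian band on which the Liouville form vanishes \cite[\S 2]{EGL}. Either way of matching local orientations is possible. As a pair, the handle is $[-1,1]\times(D^3,\text{a diameter})$. Over each foot, the cover is the union of the given section and the connected double cover. So both the cover and the section extend over the handle.

Three bands join the four disks into one disk. The Liouville form has a primitive on this disk which is constant near its boundary. Further bands therefore give an exact Lagrangian diffeomorphic to any prescribed connected surface with nonempty boundary.

\emph{Step 2: Killing $\pi_1(W)$.} Since $W$ is Weinstein, $\pi_1(W)$ is generated by finitely many loops in $\partial W\setminus\partial L$. The monodromy of such a loop fixes the sheet of the section. So it is either trivial or equal to the monodromy of a meridian of $\partial L$. After multiplying by meridians, all these loops have trivial monodromy. Represent them by a Legendrian link disjoint from $\partial L$, and attach Weinstein $2$-handles. The cover and the section extend, and $W$ becomes simply connected.

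\emph{Step 3: Closing up.} To obtain a closed orientable surface, arrange in Step 1 that $L$ is orientable, of the desired genus, and has connected boundary. Attach a Weinstein $2$-handle along $\partial L$. Its core closes $L$ to an exact Lagrangian $\overline L$.

The meridian is central in the fundamental group of the normal circle bundle of $L$. So the monodromy on this bundle takes values in the group of order two generated by the meridian. In particular, it is trivial on the parallel of $\partial L$ that bounds a parallel of $L$. The handle framing differs from this parallel by $-\chi(\overline L)$ meridians, an even number. So the framing curve also has trivial monodromy. The cover now extends over the handle minus its core, as a trivial sheet together with a double cover, and the trivial sheet extends the section.

In every case Lemma \ref{lem:obstruction} applies. Since the Liouville field of a Weinstein structure is tangent to its cocores, this proves all the assertions.
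\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $L\subset W$ be the disk of Theorem \ref{thm:main}. It is smoothly isotopic to a symplectic disk with transverse boundary \cite{El95,CGHS}. Its exterior $X$ is a Liouville domain, and $W$ is recovered from $X$, up to Liouville homotopy, by attaching a Weinstein handle with cocore $L$ \cite{CET}. Stein and Weinstein $4$-manifolds are built from handles of index at most $2$, and $X$ is not.
\end{proof}

\subsection{Questions}
An orientable Lagrangian filling in the standard $B^4$ can be perturbed to a symplectic surface, and so is ribbon \cite{BO}. It therefore has no obstructing cover. This argument is not available for non-orientable fillings.

\begin{question}
Is there a non-regular exact Lagrangian filling in the standard $B^4$? Can a non-orientable one fail to be ribbon?
\end{question}

The obstruction for disks uses codimension two in an essential way, and Theorem \ref{thm:torus} uses a nonzero class in $H^1(W;\R)$.

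\begin{question}
Are there non-regular Lagrangian disks or spheres in Weinstein domains of dimension at least six?
\end{question}

\end{document}
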